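\documentclass{amsart}

\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}

\title{Kelvin's problem in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kelvin's problem asks for the least perimeter per cell in a partition of $\R^N$ into cells of unit volume. We solve it asymptotically, as $N$ goes to infinity. The answer is $2\sqrt{\pi e N}+O(\sqrt{\log N})$, which is asymptotic to $\sqrt2$ times the perimeter of a ball, and the Voronoi cells of a suitable lattice achieve it. We also find the sharp constant in the cubical foam problem: the least perimeter of a set tiling the space by integer translations is $(2\sqrt2\,\pi+o(1))\sqrt N$. Finally, we construct a convex tile of this kind with perimeter $O(\sqrt{N\log N})$.
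\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{10cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Kelvin's constant}

By a {\it foam} we mean a countable family $\mathcal F=\{E_i\}$ of subsets of $\R^N$ with locally finite perimeter, called {\it cells}, such that $\sum_i 1_{E_i}=1$ almost everywhere. Cells need not be bounded or connected. We define the {\it perimeter density} of $\mathcal F$ and {\it Kelvin's constant} by
\[
\mathcal P(\mathcal F)=\liminf_{R\to\infty}\frac{1}{|B_R|}\sum_i P(E_i;B_R),\qquad
\mathcal K_N=\inf\Big\{\mathcal P(\mathcal F)\, :\, |E_i|=1 \mbox{ for every } i\Big\}.
\]
Here $P(E;B_R)$ is the perimeter of $E$ inside the ball $B_R$, so each wall is counted twice.

The problem of finding the best foam was raised by Kelvin in 1887, see \cite{Ke}. For $N=2$ the hexagonal honeycomb is optimal, by a theorem of Hales \cite{Ha}. For $N=3$, Kelvin's candidate was beaten by Weaire and Phelan \cite{WP}, and to our knowledge $\mathcal K_N$ is not known for any $N\ge 3$. If $\omega_N$ is the volume of the unit ball, in every dimension one has
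\begin{equation}
\label{known1}
N\,\omega_N^{\frac1N}\le \mathcal K_N\le 2\,N\,\omega_N^{\frac1N},\qquad \mbox{ where }\quad N\,\omega_N^{\frac1N}\sim\sqrt{2\pi e N}.
\end{equation}
The first bound is the isoperimetric inequality. The second one is given by the Voronoi cells of a Minkowski--Hlawka lattice, see for example Cesaroni and Novaga \cite{CN}.

\subsection{Three questions}

The gap in \eqref{known1} leads to our first question:
\begin{equation}
\label{Q1}
\mbox{\it does $\mathcal K_N/\sqrt N$ converge, and to which number?}
\tag{\bf Q1}
\end{equation}
In particular, one would like to know whether the cells of a high-dimensional foam can be as efficient as balls.

A much studied variant is obtained by prescribing the periods. A set $E$ is a {\it tile} for a lattice $\Gamma$ if $\{E+z\}_{z\in\Gamma}$ is a foam. The {\it cubical foam problem} asks for
\[
\mathcal C_N=\inf\Big\{P(E)\, :\, E \mbox{ is a tile for } \Z^N\Big\}.
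\]
Choe \cite{Ch} solved it for $N=2$. Feige, Kindler and O'Donnell \cite{FKO} linked the growth of $\mathcal C_N$ to parallel repetition of games. Building on the work of Raz \cite{Ra}, Kindler, O'Donnell, Rao and Wigderson \cite{KORW} then showed that the cube is very far from optimal:
\begin{equation}
\label{known2}
\big(\sqrt{2\pi e}-o(1)\big)\sqrt N\le \mathcal C_N\le 4\pi\sqrt N.
\end{equation}
Alon and Klartag \cite{AK} gave another proof, based on Cheeger's inequality. We are not aware of any improvement of the leading constants in \eqref{known1} or \eqref{known2}. Thus we ask:
\begin{equation}
\label{Q2}
\mbox{\it what is the sharp constant in \eqref{known2}?}
\tag{\bf Q2}
\end{equation}
The constructions of \cite{AK, KORW} do not give convex tiles. Naor and Regev \cite{NR} found a convex tile for $\Z^N$ with perimeter $N^{1/2+o(1)}$, more precisely $\sqrt N\exp(O(\sqrt{\log N}))$. Ball, B\"or\"oczky and Naor \cite{BBN} showed that such a tile needs superpolynomially many facets. Our last question is:
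\begin{equation}
\label{Q3}
\mbox{\it how much perimeter does convexity cost?}
\tag{\bf Q3}
\end{equation}
Two observations indicate what to expect.
\begin{enumerate}
\item Estimating one cell at a time leads to Cheeger's constant $h_1(\Omega)=\inf_{E\subseteq\Omega}P(E)/|E|$. For a ball of unit volume, this is the lower bound in \eqref{known1}. For the unit cube it is at most $2\pi\sqrt N$, by Cheeger's inequality. Hence no bound on $P(E)/|E|$ valid for all sets disjoint from their integer translates can exceed $2\pi\sqrt N$.
\vskip.2cm
\item In a generic Voronoi tessellation, a typical point of a wall sees the two nearest centers in almost orthogonal directions. The wall is then tilted by $\pi/4$ with respect to the sphere, and this costs a factor $\sqrt2$. The effect is visible in the formulas for the Poisson--Voronoi tessellation \cite{Mo}, whose cells however have unequal volumes.
\end{enumerate}
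The main point of this paper is that {\it no foam can avoid this factor}.

\subsection{Main results}
In what follows $C$ denotes a universal constant, which may change from line to line.
\begin{enumerate}
\item {\bf Kelvin's problem}: for every $N\ge 2$ we have
\[
\Big|\mathcal K_N-2\sqrt{\pi e N}\Big|\le C\sqrt{\log N},\qquad\mbox{ and so }\qquad \lim_{N\to\infty}\frac{\mathcal K_N}{N\,\omega_N^{1/N}}=\sqrt2.
\]
The lower bound holds for every foam with cells of volume at most $1$, while the upper bound is achieved by the translates of one convex polytope (Theorem \ref{thm:kelvin}). This settles \eqref{Q1}.
\vskip.2cm
\item {\bf Cubical foams}: for every $N\ge 2$ we have
\[
2\pi\sqrt{2N}-C\,(N\log N)^{\frac14}\le \mathcal C_N\le 2\pi\sqrt{2N},
\]
see Theorem \ref{thm:cubic}. This improves both sides of \eqref{known2} and settles \eqref{Q2}.
\vskip.2cm
\item {\bf Convex tiles}: there is a convex tile for $\Z^N$ with perimeter at most $C\sqrt{N\log N}$, see Theorem \ref{thm:convex}. This improves on \cite{NR}, but it is only a partial answer to \eqref{Q3}: we do not know whether the logarithm can be removed.
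\end{enumerate}

\begin{remark}[The method]
The scheme of the lower bounds loosely resembles Brasco's comparison of generalized Cheeger constants \cite[Theorem 4.1]{Bra}. There, an isoperimetric estimate is obtained in three steps. One attaches to the set the solution of an auxiliary PDE, namely its $p-$torsion function. One looks at it through a window of carefully tuned size. Finally, one controls it by a Moser iteration, whose constants survive the limit $p\searrow 1$.

Our proof also has three steps. However, the constants in \cite{Bra} grow very fast with $N$, while each of our steps must be asymptotically lossless. Our auxiliary function solves the heat equation, the window is Gaussian, and the iteration is Gross' continuous one \cite{Gr}. It is essential that $p\searrow 1$: with $p=2$ we would lose precisely the factor $\sqrt2$.

For a single set, the passage from logarithmic Sobolev inequalities to isoperimetry through a semigroup goes back to Ledoux \cite{Le} and to Bakry and Ledoux \cite{BL}. The interaction between cells enters through the Gaussian multi-bubble theorem of Milman and Neeman \cite{MN}, which is the one deep result we quote. To use it, we put it in an additive form (Proposition \ref{prop:additive}). For \eqref{Q2}, we also need a logarithmic Sobolev inequality adapted to $\Z^N$ (Lemma \ref{lemma:packing}).
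\end{remark}

\begin{remark}
We do not claim that the error terms are optimal, and our estimates give nothing new in low dimension. It would be interesting to find the second term in the expansions of $\mathcal K_N$ and $\mathcal C_N$.
\end{remark}

\subsection{Plan of the paper}
Section \ref{sec:2} lists the quoted results and the two functional inequalities we need. Section \ref{sec:3} contains the general lower bound. The constants $\mathcal K_N$ and $\mathcal C_N$ are treated in Section \ref{sec:4}, and convex tiles in Section \ref{sec:5}. The $L^p$ estimate for the heat flow and a one-dimensional inequality are proved in Appendices \ref{sec:A} and \ref{sec:B}.

\section{Preliminaries}
\label{sec:2}

We write $P(E;A)=|\nabla 1_E|(A)$ and $P(E)=P(E;\R^N)$, and refer to \cite{Ma} for sets of finite perimeter. If $E$ is a tile for a lattice $\Gamma$ of covolume $1$, then
\begin{equation}
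\label{periodic}
\mathcal P\big(\{E+z\}_{z\in\Gamma}\big)=P(E).
\end{equation}
Indeed, $\sum_z P(E+z;B_R)$ is the integral of $\#\{z\in\Gamma: x+z\in B_R\}$ with respect to $|\nabla 1_E|$, and this counting function is asymptotic to $|B_R|$, uniformly in $x$.

We denote by $\gamma$ the standard Gaussian measure, in any dimension $n$, and set
\[
P_\gamma(A)=(2\pi)^{-\frac n2}\int_{\R^n} e^{-\frac{|y|^2}{2}}\,d|\nabla 1_A|(y).
\]
For $n=1$, the density and the distribution function of $\gamma$ are $\varphi$ and $\Phi$. We will use the following three results.

\begin{theorem}[Milman--Neeman \cite{MN}]
\label{thm:MN}
Let $2\le k\le n+1$ and let $v_1,\dots,v_k>0$ have sum $1$. Among all Borel partitions $\{A_1,\dots,A_k\}$ of $\R^n$ with $\gamma(A_i)=v_i$, the sum $\sum_i P_\gamma(A_i)$ is minimized by the Voronoi cells of $k$ suitably placed equidistant points.
\end{theorem}

\begin{theorem}[Logarithmic Sobolev inequality {\cite[Theorem 8.14]{LL}}]
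\label{thm:LS}
For every $a>0$ and every non-trivial $g\in H^1(\R^N)$,
\[
\int g^2\log\frac{g^2}{\|g\|_{L^2}^2}\,dx+N\,(1+\log a)\int g^2\,dx\le \frac{a^2}{\pi}\int|\nabla g|^2\,dx.
\]
\end{theorem}

\begin{theorem}[Siegel \cite{Si}]
\label{thm:siegel}
For $N\ge2$, there is a random lattice $\Gamma\subseteq\R^N$ of covolume $1$ such that $\Ex\sum_{v\in\Gamma\setminus\{0\}}F(v)=\int F\,dx$ for every Borel function $F\ge0$.
\end{theorem}

To a measurable set $E$ with $0<|E|<\infty$ we attach the solution of the heat equation
\[
u_E(t,\cdot)=G_t\ast 1_E,\qquad G_t(x)=(4\pi t)^{-\frac N2}\,e^{-\frac{|x|^2}{4t}}.
\]
For $t>0$ we have $0<u_E<1$ and $\int u_E\,dx=|E|$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{fisher}
\frac{|\nabla u_E|^2}{u_E}\le \frac{|\nabla G_t|^2}{G_t}\ast 1_E\in L^1(\R^N).
\end{equation}
Thus, for $p>1$, the function $g=u_E(t,\cdot)^{p/2}$ belongs to $H^1(\R^N)$ and $g^2\log g^2$ is integrable. Given $\Lambda,\beta>0$, we say that $E$ is {\it $(\Lambda,\beta)-$admissible} if
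\begin{equation}
\label{adm}
\Lambda\int g^2\,dx+\beta\int g^2\log g^2\,dx\le\int|\nabla g|^2\,dx,
\end{equation}
for all these functions $g$, with $t>0$ and $p>1$. We need two classes of examples.

\begin{lemma}[Volume constraint]
\label{lemma:volume}
If $0<|E|\le 1$, then $E$ is $(\pi e N/2,\,\pi e)-$admissible.
\end{lemma}
\begin{proof}
Use Theorem \ref{thm:LS} with $a^2=1/e$, and observe that $\|g\|^2_{L^2}\le |E|\le1$.
\end{proof}

\begin{lemma}[Packing constraint]
\label{lemma:packing}
Suppose that $|E|>0$ and $\sum_{z\in\Z^N}1_{E+z}\le 1$ almost everywhere. Then $E$ is $\big((\pi-\eta)^2N,\,60/\eta^2\big)-$admissible, for every $0<\eta\le1$.
\end{lemma}
\begin{proof}
Let $g=u_E(t,\cdot)^{p/2}$ and set
\[
S(x)=\sum_{z\in\Z^N}g(x+z)^2,\qquad S_j(x)=\sum_{k\in\Z}g(x+k\,\mathbf e_j)^2.
\]
Since $g^2\le u_E$, the assumption gives $S\le 1$. We apply Lemma \ref{lemma:1d} on almost every line parallel to $\mathbf e_j$, integrate, and sum over $j$. This yields
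\begin{equation}
\label{lines}
(\pi-\eta)^2N\int g^2\,dx\le\int|\nabla g|^2\,dx+\frac{60}{\eta^2}\sum_{j=1}^N\int g^2\log\frac{S_j}{g^2}\,dx.
\end{equation}
Fix $x\in[0,1)^N$ and let $Z$ be a random point of $\Z^N$, equal to $z$ with probability $g(x+z)^2/S(x)$. Conditioning decreases Shannon's entropy $H$, so by the chain rule
\[
\sum_{j=1}^N H\big(Z_j\,\big|\,(Z_i)_{i\ne j}\big)\le \sum_{j=1}^N H\big(Z_j\,\big|\,(Z_i)_{i< j}\big)=H(Z).
\]
We multiply by $S(x)$ and integrate over $[0,1)^N$, obtaining
\[
\sum_{j=1}^N\int g^2\log\frac{S_j}{g^2}\,dx\le\int g^2\log\frac{S}{g^2}\,dx\le-\int g^2\log g^2\,dx.
\]
Together with \eqref{lines}, this is \eqref{adm}.
\end{proof}

\section{A lower bound for clusters}
\label{sec:3}

We introduce the function
\[
m(v)=\int_0^1\Phi^{-1}(s^v)\,ds,\qquad 0<v\le1.
\]
This is the mean of a random variable with distribution function $\Phi^{1/v}$. For instance, $m(1/k)$ is the expected maximum of $k$ independent standard Gaussians.

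\begin{lemma}
\label{lemma:m}
We have $m\ge 0$. Moreover, for every $\ell\ge1$ and $0<v\le 1$,
\begin{equation}
\label{mbound}
m(v)\ge\sqrt{2\ell}\,\left(\frac54-\frac{e^2}{4}\,(\ell\, v)^{\frac2\ell}\right)-\frac{\sqrt{2\pi}}{\ell}.
\end{equation}
\end{lemma}
\begin{proof}
Since $s^v\ge s$, we have $m(v)\ge m(1)=0$. This also proves \eqref{mbound} when $\ell\, v>1$, because its right-hand side is then negative.

Let $b\in\R$. By concavity of $\log\Phi$, for $x\le b$ we have
\[
\log\Phi(x)\le\log\Phi(b)+\frac{\varphi(b)}{\Phi(b)}\,(x-b)\le\varphi(b)\,(x-b).
\]
Therefore
\[
m(v)\ge b-\int_{-\infty}^b\Phi(x)^{\frac1v}\,dx\ge b-\frac{v}{\varphi(b)}.
\]
If $\ell\, v\le1$, we write $\ell\, v=e^{-\ell r}$ with $r\ge0$ and take $b=\sqrt{2\ell r}$. This gives $m(v)\ge\sqrt{2\ell r}-\sqrt{2\pi}/\ell$.

It remains to see that $4\sqrt r\ge 5-e^{2(1-r)}$. With $w=1-\sqrt r\le 1$, this reads $e^{4w-2w^2}\ge1+4w$, which is trivial for $w\le-1/4$. On $(-1/4,1]$, the function $4w-2w^2-\log(1+4w)$ has derivative $4w\,(3-4w)/(1+4w)$. It vanishes at $0$ and is positive at $1$, hence it is non-negative.
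\end{proof}

The next inequality has two useful features: the number of cells is unrestricted, and its right-hand side is a sum of contributions of single cells.

\begin{proposition}
\label{prop:additive}
For every finite or countable Borel partition $\{A_i\}$ of $\R^N$ into sets of positive measure,
\[
\sum_i P_\gamma(A_i)\ge\sqrt2\,\sum_i\gamma(A_i)\,m\big(\gamma(A_i)\big).
\]
\end{proposition}
\begin{proof}
Set $v_i=\gamma(A_i)$. The case of one cell is trivial, so suppose first that there are $2\le k<\infty$ cells. We apply Theorem \ref{thm:MN} to the sets $A_i\times\R^k$, which have the same Gaussian measures and perimeters. Up to an orthogonal transformation of $\R^{N+k}$, any $k$ equidistant points have the form $c\,\mathbf e_i-a$, with $c>0$ and $a\in\R^{N+k}$. Hence $\sum_iP_\gamma(A_i)\ge\sum_iP_\gamma(V_i)$, where
\[
V_i=\Big\{y\, :\, y_i+a_i\ge y_j+a_j \mbox{ for } j=1,\dots,k\Big\}\qquad\mbox{ and }\qquad\gamma(V_i)=v_i.
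\]
On each facet of $V_i$ the outer normal is $(\mathbf e_j-\mathbf e_i)/\sqrt2$, for some $j\neq i$. The Divergence Theorem thus gives $P_\gamma(V_i)=\sqrt2\int_{V_i}y_i\,d\gamma$. Let $Y$ be a standard Gaussian vector and let $I$ be the index such that $Y\in V_I$. We have shown that
\[
\sum_i P_\gamma(A_i)\ge\sqrt2\;\Ex\, Y_I.
\]
For any other random index $J$ we have $Y_I+a_I\ge Y_J+a_J$. If $J$ has the same law as $I$, it follows that $\Ex\,Y_I\ge\Ex\,Y_J$.

We take for $J$ the index which maximizes $T_i=\Phi(Y_i)^{1/v_i}$. The variables $T_i$ are independent, with $\mathbb P(T_i\le s)=s^{v_i}$ for $0<s<1$. Therefore
\[
\mathbb P(J=i,\ T_i\in ds)=v_i\,s^{v_i-1}\prod_{j\ne i}s^{v_j}\,ds=v_i\,ds.
\]
So $J$ has the required law. Since $Y_i=\Phi^{-1}(T_i^{v_i})$, we get $\Ex\,Y_J=\sum_i v_i\,m(v_i)$, as desired.

If there are infinitely many cells, we merge those with $i\ge k$ into one. This does not increase the sum of the perimeters. We apply the finite case, discard the non-negative term of the merged cell and let $k$ go to $\infty$.
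\end{proof}

We now slide the Gaussian window over the space. This gives the central estimate of the paper.

\begin{theorem}
\label{thm:cluster}
There are universal constants $\kappa_0,C_0>1$ with the following property. Let $\Lambda,\beta>0$ satisfy $\kappa:=\Lambda/\beta\ge\kappa_0$. Let $\{E_i\}_{i\ge1}$ be finitely or countably many disjoint $(\Lambda,\beta)-$admissible Borel sets, whose union $U$ has finite measure. Then
\begin{equation}
\label{cluster}
P(U)+\sum_{i\ge1}P(E_i)\ge 2\sqrt{2\Lambda}\,\left(1-C_0\sqrt{\frac{\log\kappa}{\kappa}}\right)|U|.
\end{equation}
\end{theorem}
\begin{proof}
We may assume that the left-hand side is finite.
\vskip.2cm\noindent
{\bf Part 1: localization.} Set $E_0=\R^N\setminus U$. Fix $t>0$ and write $u_i=G_t\ast 1_{E_i}$. For every $x\in\R^N$, the sets $A_i=(E_i-x)/\sqrt{2t}$ with $i\ge0$ form a partition of $\R^N$. By a change of variables,
\[
\gamma(A_i)=u_i(x),\qquad P_\gamma(A_i)=\sqrt{2t}\int G_t(x-y)\,d|\nabla 1_{E_i}|(y).
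\]
We apply Proposition \ref{prop:additive}, discard the term $i=0$ on its right-hand side, and integrate in $x$. We obtain
\begin{equation}
\label{window}
P(U)+\sum_{i\ge1}P(E_i)\ge\frac{1}{\sqrt t}\sum_{i\ge1}\int u_i\,m(u_i)\,dx.
\end{equation}
\vskip.2cm\noindent
{\bf Part 2: choice of the window and of the exponent.} We set
\[
\ell=\sqrt{\kappa\log\kappa},\qquad L=\ell+\log\ell+3,\qquad p=1+\frac2\ell.
\]
If $\kappa_0$ is large, then $\ell\ge2$ and $L\le\kappa/2$. We define $t$ by $\kappa\,(1-e^{-4\beta t})=L$. Then $4\beta t=-\log(1-L/\kappa)\le L/(\kappa-L)$, that is
\begin{equation}
\label{time}
\frac1t\ge\frac{4\Lambda}{L}\left(1-\frac L\kappa\right).
\end{equation}
Since $2\log\ell\le\ell$, we have $L\ge(\ell+2)\,(1+\ell^{-1}\log\ell)$. Proposition \ref{prop:Lp} therefore gives
\[
\int u_i^p\,dx\le |E_i|\exp\left(-\frac{2L}{\ell+2}\right)\le e^{-2}\,\ell^{-\frac2\ell}\,|E_i|.
\]
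We multiply \eqref{mbound} by $v=u_i(x)$ and integrate. By the last estimate,
\[
\int u_i\,m(u_i)\,dx\ge\left(\sqrt{2\ell}-\frac{\sqrt{2\pi}}{\ell}\right)|E_i|.
\]
We insert this and \eqref{time} in \eqref{window}, and get
\[
P(U)+\sum_{i\ge1}P(E_i)\ge2\sqrt{2\Lambda}\;\sqrt{1-\frac L\kappa}\;\sqrt{\frac\ell L}\;\left(1-\frac{\sqrt\pi}{\ell^{3/2}}\right)|U|.
\]
The quantities $L/\kappa$, $1-\ell/L$ and $\ell^{-3/2}$ are all at most $C\sqrt{\log\kappa/\kappa}$. This proves \eqref{cluster}.
\end{proof}

\begin{corollary}
\label{coro:foam}
Let $\kappa=\Lambda/\beta\ge\kappa_0$. Let $\mathcal F=\{E_i\}$ be a foam such that each set $E_i\cap B_R$ is either negligible or $(\Lambda,\beta)-$admissible. Then
\[
\mathcal P(\mathcal F)\ge 2\sqrt{2\Lambda}\,\left(1-C_0\sqrt{\frac{\log\kappa}{\kappa}}\right).
\]
\end{corollary}
\begin{proof}
Up to negligible sets, the cells form a Borel partition of $\R^N$. For almost every $R$ we have
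\[
P(E_i\cap B_R)=P(E_i;B_R)+\mathcal H^{N-1}(E_i\cap\partial B_R)\qquad\mbox{ for every } i,
\]
see \cite[Lemma 15.12]{Ma}. We apply Theorem \ref{thm:cluster} to the non-negligible sets $E_i\cap B_R$. If $c$ denotes the claimed lower bound, we get
\[
\sum_iP(E_i;B_R)+2\,P(B_R)\ge c\,|B_R|.
\]
By monotonicity of the sum, this extends to every $R$. We divide by $|B_R|$ and let $R$ go to $\infty$.
\end{proof}

\section{The two sharp constants}
\label{sec:4}

The {\it Voronoi cell} $V$ of a lattice $\Gamma$ is the set of points which are at least as close to the origin as to any other point of $\Gamma$. It is a symmetric convex polytope and a tile for $\Gamma$. Each facet lies on the bisector of $0$ and some $v\in\Gamma$, and there the outer normal $\nu$ satisfies $\langle x,\nu\rangle=|v|/2$. In dimension $n$, the Divergence Theorem gives
\begin{equation}
\label{cone}
\int_{\partial V}\langle x,\nu\rangle\,d\mathcal H^{n-1}=n\,|V|.
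\end{equation}

\begin{theorem}[Kelvin's problem]
\label{thm:kelvin}
Let $N\ge2$. Every foam $\mathcal F$ whose cells have volume at most $1$ satisfies
\[
\mathcal P(\mathcal F)\ge 2\sqrt{\pi eN}-C\sqrt{\log N}.
\]
Moreover, there is a lattice of covolume $1$ whose Voronoi cell $V$ satisfies
\[
P(V)\le 2\sqrt{\pi eN}+C\sqrt{\log N}.
\]
In particular, $|\mathcal K_N-2\sqrt{\pi eN}|\le C\sqrt{\log N}$.
\end{theorem}
\begin{proof}
By enlarging $C$, we may assume that $N$ is large. The lower bound follows from Lemma \ref{lemma:volume} and Corollary \ref{coro:foam}, with $\Lambda=\pi eN/2$ and $\kappa=N/2$. In view of \eqref{periodic}, we only need to construct the lattice.

Let $\Gamma$ be the random lattice of Theorem \ref{thm:siegel}. We define $r_0<r_1<r_2$ by $|B_{r_k}|=N^k$, and set $\varepsilon^2=12\log N/(N-1)$. Stirling's formula gives
\[
\frac{N}{r_0}\le\sqrt{2\pi eN}\qquad\mbox{ and }\qquad\frac{\omega_{N-1}}{\omega_N\, r_0}\le C.
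\]
We split $\partial V$ into three parts:
\[
\Sigma_1=\partial V\setminus B_{r_2},\qquad \Sigma_2=\left\{x\in\partial V\cap B_{r_2}\, :\, \langle x,\nu\rangle\le r_2\sqrt{\tfrac{1-\varepsilon}{2}}\right\},\qquad \Sigma_3=\partial V\setminus(\Sigma_1\cup\Sigma_2).
\]
\vskip.2cm\noindent
{\bf Part 1: far points.} We use a second moment argument, classical in the theory of lattice coverings \cite{Ro}. Let $f(x)=\#(\Gamma\cap B_{r_1}(x))$. Then
\[
\int_Vf\,dx=N\qquad\mbox{ and }\qquad\int_Vf^2\,dx=\sum_{v\in\Gamma}|B_{r_1}\cap B_{r_1}(v)|.
\]
By Theorem \ref{thm:siegel} the last sum has mean $N+N^2$, so $\Ex\int_V(f-N)^2dx=N$. Since $f=0$ on $V\setminus B_{r_1}$, we get $\Ex\,|V\setminus B_{r_1}|\le1/N$. Thus, with probability at least $3/4-2^{-N}$,
\begin{equation}
\label{good}
|V\setminus B_{r_1}|\le\frac4N\qquad\mbox{ and }\qquad\Gamma\cap B_{r_0/2}=\{0\}.
\end{equation}
Assume \eqref{good} and let $W$ be the cone with vertex $0$ and base $\Sigma_1$. We have $W\cap B_{r_1}\subseteq(r_1/r_2)\,W$, hence $(1-1/N)\,|W|\le4/N$. As $\langle x,\nu\rangle\ge r_0/4$ on $\partial V$, we conclude that
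\[
\mathcal H^{N-1}(\Sigma_1)\le\frac{4}{r_0}\int_{\Sigma_1}\langle x,\nu\rangle\,d\mathcal H^{N-1}=\frac{4N\,|W|}{r_0}\le\frac{32}{r_0}.
\]
\vskip.2cm\noindent
{\bf Part 2: near facets.} The bisector of $0$ and $v$ meets $B_{r_2}$ in an $(N-1)-$dimensional ball of radius $(r_2^2-|v|^2/4)^{1/2}$. We use Theorem \ref{thm:siegel} and polar coordinates, with $|v|=2\,r_2\,s$. This gives
\[
\Ex\,\mathcal H^{N-1}(\Sigma_2)\le 2N\,\omega_N\,\omega_{N-1}\,r_2^{2N-1}\int_0^{\sqrt{(1-\varepsilon)/2}}\big(4s^2(1-s^2)\big)^{\frac{N-1}{2}}ds
\le C\,N^5\,(1-\varepsilon^2)^{\frac{N-1}2}\le\frac CN.
\]
Hence there is a lattice which satisfies both \eqref{good} and $\mathcal H^{N-1}(\Sigma_2)\le1$.
\vskip.2cm\noindent
{\bf Part 3: the main term.} On $\Sigma_3$ we have $\langle x,\nu\rangle\ge r_0\sqrt{(1-\varepsilon)/2}$. By \eqref{cone},
\[
\mathcal H^{N-1}(\Sigma_3)\le\frac{\sqrt2\,N}{r_0\sqrt{1-\varepsilon}}\le2\sqrt{\pi eN}+C\sqrt{\log N}.
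\]
Adding the three estimates, we conclude.
\end{proof}

\begin{theorem}[Cubical foams]
\label{thm:cubic}
For every $N\ge2$ we have
\[
2\pi\sqrt{2N}-C\,(N\log N)^{\frac14}\le\mathcal C_N\le2\pi\sqrt{2N}.
\]
\end{theorem}
\begin{proof}
{\bf Part 1: lower bound.} We may assume that $N$ is large. Every non-negligible subset of a tile satisfies the assumption of Lemma \ref{lemma:packing}. We take
\[
\eta=\left(\frac{\log N}{N}\right)^{\frac14},\qquad\Lambda=(\pi-\eta)^2N,\qquad\beta=\frac{60}{\eta^2}.
\]
Then $\kappa$ is comparable to $\sqrt{N\log N}$, so that $\sqrt{\log\kappa/\kappa}\le C\eta$. By Corollary \ref{coro:foam} and \eqref{periodic}, every tile has perimeter at least $2\pi\sqrt{2N}\,(1-C\eta)$, as claimed.
\vskip.2cm\noindent
{\bf Part 2: upper bound.} As in \cite{AK,KORW}, we use translates of the squared first Dirichlet eigenfunction of the cube. In those papers, level sets are removed one after the other. We let the translates compete simultaneously instead, by means of exponential clocks, a device known from rounding algorithms \cite{BNS}.

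For $a\in\{0,1/3,2/3\}^N$, we set
\[
\rho_a(x)=\prod_{j=1}^N\frac23\cos^2\big(\pi(x_j-a_j)\big),\qquad \sigma_a=\nabla\log\rho_a,\qquad Q_a=a+\left(-\frac12,\frac12\right)^N.
\]
The three translates of $\cos^2(\pi\,\cdot)$ add up to $3/2$, and so do those of $\sin^2(\pi\,\cdot)$. Therefore
\begin{equation}
\label{unity}
\sum_a\rho_a=1\qquad\mbox{ and }\qquad\sum_a\rho_a\,|\sigma_a|^2=4\pi^2N\quad\mbox{ almost everywhere}.
\end{equation}
Let $\{\tau_a\}$ be independent exponential variables with mean $1$, and define
\[
A_a=\left\{x\in\R^N\, :\, \frac{\rho_a(x)}{\tau_a}>\frac{\rho_b(x)}{\tau_b}\mbox{ for every } b\ne a\right\},\qquad E=\bigcup_a\,(A_a\cap Q_a).
\]
The sets $A_a$ are disjoint and $\Z^N-$periodic. By Fubini's Theorem, almost surely they cover almost all of $\R^N$. In this case $\sum_z 1_{E+z}=1$ almost everywhere.

We have $A_a\cap Q_a=\{w_a>\tau_a\}$, where
\[
w_a=\frac{1_{Q_a}\,\rho_a}{\max_{b\ne a}(\rho_b/\tau_b)}.
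\]
This function does not depend on $\tau_a$. It is Lipschitz with compact support, because $\rho_a$ vanishes on $\partial Q_a$ and $\sum_{b\ne a}\rho_b\ge1/3$. We average over $\tau_a$ first and use the Coarea Formula, obtaining
\[
\Ex\,P(A_a\cap Q_a)=\int_{Q_a}\Ex\big[e^{-w_a}\,|\nabla w_a|\big]\,dx.
\]
Fix $x\in Q_a$ where no $\rho_b$ vanishes, and let $\theta=\min_{b\ne a}\tau_b/\rho_b(x)$. The probability that this minimum is attained at $b$ and belongs to $d\theta$ is $\rho_b\,e^{-(1-\rho_a)\theta}d\theta$. Almost surely the minimizer $b$ is unique, and then at $x$ we have $w_a=\rho_a\,\theta$ and $\nabla w_a=\rho_a\,\theta\,(\sigma_a-\sigma_b)$. Hence
\[
\Ex\big[e^{-w_a}|\nabla w_a|\big]=\sum_{b\ne a}\rho_a\,\rho_b\,|\sigma_a-\sigma_b|\int_0^\infty\theta\,e^{-\theta}\,d\theta=\sum_b\rho_a\,\rho_b\,|\sigma_a-\sigma_b|.
\]
We sum over $a$. By periodicity, the Cauchy--Schwarz inequality and \eqref{unity},
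\[
\Ex\,P(E)\le\int_{(0,1)^N}\Big(\sum_{a,b}\rho_a\,\rho_b\,|\sigma_a-\sigma_b|^2\Big)^{\frac12}dx\le\int_{(0,1)^N}\Big(2\sum_a\rho_a\,|\sigma_a|^2\Big)^{\frac12}dx=2\pi\sqrt{2N}.
\]
Some realization of $E$ is therefore a tile with the required perimeter.
\end{proof}

\begin{remark}
The two theorems give $\mathcal C_N/\mathcal K_N\to\sqrt{2\pi/e}\approx1.52$. Thus prescribing the cubic lattice has a definite cost, even in the limit.
\end{remark}

\section{Convex tiles for the cubic lattice}
\label{sec:5}

As in \cite{NR}, we combine a tile for a sublattice with a tile for the corresponding quotient. In our case the sublattice has rank one, so the tile is a long oblique prism and no recursion is needed. The richness of these quotients of $\Z^N$ was observed by Sloane, Vaishampayan and Costa \cite{SVC}.

\begin{theorem}
\label{thm:convex}
For every $N\ge2$ there is a convex polytope $K$ which is a tile for $\Z^N$ and satisfies $P(K)\le C\sqrt{N\log N}$.
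\end{theorem}
\begin{proof}
For bounded $N$ we can take the cube. We thus assume that $n=N-1$ is large, and work in $\R^n$. Set
\[
\varrho^2=\frac{n}{64\log n},\qquad B=B_\varrho,\qquad Q=\left(-\frac12,\frac12\right)^n.
\]
For a unit vector $\theta$, the set $\{x\in B:|\langle x,\theta\rangle|\ge1/4\}$ is covered by two half-balls of radius $(\varrho^2-1/16)^{1/2}$. Hence
\begin{equation}
\label{caps}
\Big|\Big\{x\in B\, :\, |\langle x,\theta\rangle|\ge\tfrac14\Big\}\Big|\le e^{-\frac{n}{32\varrho^2}}\,|B|=\frac{|B|}{n^2}.
\end{equation}
In particular, $|B\cap Q|\ge(1-1/n)\,|B|$. Since $|B|\le2^{-n}$, by Bertrand's postulate there is a prime $q\ge 2^n$ such that $n\le q\,|B|\le3n$.
\vskip.2cm\noindent
{\bf Part 1: an auxiliary lattice.} Let $a$ be uniformly distributed in $\{0,\dots,q-1\}^n$. Let $\Gamma=\Z^n+\Z\,a/q$, with Voronoi cell $V\subseteq\overline Q$.

For $1\le k<q$, the point $ka/q$ is uniformly distributed in $(q^{-1}\Z^n)/\Z^n$. The probability that one of the cosets $ka/q+\Z^n$ meets $B_{\varrho/2}$ is thus at most
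\[
q^{1-n}\,\#\big(q^{-1}\Z^n\cap B_{\varrho/2}\big)\le q\,|B_{3\varrho/4}|\le3n\left(\frac34\right)^n.
\]
Note that this event includes the case $a=0$.

Next, let $y$ be uniform in $Q$ and independent of $a$, and condition on its class modulo $q^{-1}\Z^n$. Taken modulo $\Z^n$, the points $y+ka/q$ with $0\le k<q$ are then pairwise independent, and uniform on a translated grid of mesh $1/q$. The convex set $B\cap Q$ contains $B_{1/2}$. Hence, for any point of $(1-\sqrt n/q)\,(B\cap Q)$, the nearest grid point lies in $B\cap Q$. The expected number of our $q$ points which fall in $B\cap Q$ is therefore at least
\[
q\left(1-\frac{\sqrt n}{q}\right)^n|B\cap Q|\ge\frac n2.
\]
By Chebyshev's inequality, $\mathbb P(\mathrm{dist}(y,\Gamma)\ge\varrho)\le2/n$. For fixed $a$, the probability of this event equals $|V\setminus B|/|V|$. By Markov's inequality, we can thus fix $a$ in such a way that
\[
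|V|=\frac1q,\qquad |v|\ge\frac\varrho2\ \mbox{ for every } v\in\Gamma\setminus\Z^n,\qquad|V\setminus B|\le\frac8n\,|V|.
\]
Together with \eqref{caps} and $|B|\le 3n\,|V|$, this gives for every unit vector $\theta$
\begin{equation}
\label{tails}
\Big|\Big\{x\in V\, :\, |\langle x,\theta\rangle|\ge\tfrac14\Big\}\Big|\le\frac{11}{n}\,|V|.
\end{equation}
\vskip.2cm\noindent
{\bf Part 2: perimeter of the base.} A facet of $V$ either lies on $\partial Q$, or lies on a hyperplane at distance at least $\varrho/4$ from the origin. By \eqref{cone}, the facets of the second kind have total area at most $4n\,|V|/\varrho$.

By symmetry and the Brunn--Minkowski inequality, the area of $V\cap\{x_j=s\}$ is non-increasing in $|s|$. Thus \eqref{tails} shows that $V\cap\{|x_j|=1/2\}$ has area at most $44\,|V|/n$. We sum over $j$ and obtain
\begin{equation}
\label{base}
q\,P(V)\le 44+32\sqrt{n\log n}.
\end{equation}
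\vskip.2cm\noindent
{\bf Part 3: the axis.} Let $y$ be uniform in $Q$ and let $\xi$ be the nearest point of $\Gamma$. Then $y-\xi$ is uniform in $V$, and $\mathbb P(\xi\in\Z^n)=1/q$. By \eqref{tails}, for every unit vector $\theta$
\[
\Ex\,|\langle\xi,\theta\rangle|\le\Ex\,|\langle y,\theta\rangle|+\Ex\,|\langle y-\xi,\theta\rangle|\le\frac1{\sqrt{12}}+\frac14+\frac{11}{n}\,\frac{\sqrt n}{2}\le1.
\]
So we can fix $\xi\in\Gamma\setminus\Z^n$ such that $\int_{\partial V}|\langle\xi,\nu\rangle|\,d\mathcal H^{n-1}\le2\,P(V)$. As $q$ is prime, $\xi$ generates $\Gamma/\Z^n$. We define
\[
K=\Big\{(x+s\,\xi,\,s)\, :\, x\in V,\ 0\le s\le q\Big\}\subseteq\R^N.
\]
A point $(x,s)$ belongs to $K+(z,k)$ if and only if
\[
s-q\le k\le s\qquad\mbox{ and }\qquad x-s\,\xi\in V+(z-k\,\xi).
\]
For $s\notin\Z$, the first condition selects $q$ consecutive integers $k$. As $k$ ranges over these and $z$ over $\Z^n$, the vector $z-k\,\xi$ takes each value in $\Gamma$ exactly once. Hence $K$ is a tile for $\Z^N$. Finally,
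\[
P(K)=2\,|V|+q\int_{\partial V}\sqrt{1+\langle\xi,\nu\rangle^2}\,d\mathcal H^{n-1}\le2+3\,q\,P(V),
\]
and we conclude by \eqref{base}.
\end{proof}

\appendix

\section{An $L^p$ bound for the heat flow}
\label{sec:A}

The following estimate plays the role of \cite[Proposition A.1]{Bra}. The argument is that of Gross \cite{Gr}. What matters for us is the exact rate when $p$ is close to $1$.

\begin{proposition}
\label{prop:Lp}
If $E$ is $(\Lambda,\beta)-$admissible, then for every $t>0$ and $p>1$
\[
\int u_E(t,x)^p\,dx\le|E|\,\exp\left(-\frac{p-1}{p}\;\frac\Lambda\beta\;\big(1-e^{-4\beta t}\big)\right).
\]
\end{proposition}
\begin{proof}
For $0<s\le t$, we set
\[
r(s)=1+(p-1)\,e^{-4\beta(t-s)},\qquad u=u_E(s,\cdot),\qquad g=u^{\frac{r(s)}2},\qquad F(s)=\int g^2\,dx.
\]
Observe that $r'=4\beta\,(r-1)$ and $1<r\le p$. Locally in $s$, the functions $|\Delta u|$ and $u^r\,|\log u|$ have an integrable majorant, so we can differentiate under the integral sign. By \eqref{fisher}, the field $u^{r-1}\nabla u$ and its divergence are integrable, so we can also integrate by parts. We get
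\[
F'=r\int u^{r-1}\Delta u\,dx+r'\int u^r\log u\,dx=-\frac{4\,(r-1)}{r}\left(\int|\nabla g|^2\,dx-\beta\int g^2\log g^2\,dx\right).
\]
By \eqref{adm}, it follows that
\[
\frac{F'(s)}{F(s)}\le-4\Lambda\,\frac{r(s)-1}{r(s)}\le-4\Lambda\,\frac{p-1}{p}\,e^{-4\beta(t-s)}.
\]
We integrate over $(\delta,t)$, use that $F(\delta)\le|E|$, and let $\delta$ go to $0$.
\end{proof}

\section{A one-dimensional inequality}
\label{sec:B}

A function supported in an interval of length $1$ satisfies Poincar\'e's inequality with constant $\pi^2$. We need a version which tolerates some overlap between the integer translates of the function.

\begin{lemma}
\label{lemma:1d}
Let $0<\eta\le1$ and $g\in H^1(\R)$, and set $S(x)=\sum_{k\in\Z}g(x+k)^2$. Then
\[
(\pi-\eta)^2\int_\R g^2\,dx\le\int_\R|g'|^2\,dx+\frac{60}{\eta^2}\int_\R g^2\log\frac{S}{g^2}\,dx,
\]
where the last integrand is $0$ at the points where $g$ vanishes.
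\end{lemma}
\begin{proof}
Let $I=(-1/2,1/2)$ and $\alpha=\pi-\eta$. We consider the $1-$periodic functions
\[
M(x)=\max_{k\in\Z}|g(x+k)|\qquad\mbox{ and }\qquad D(x)=\sqrt{S(x)-M(x)^2}.
\]
Since $\log(S/g^2)\ge\log(S/M^2)\ge1-M^2/S$, we have $\int_\R g^2\log(S/g^2)\,dx\ge\int_ID^2\,dx$. It is thus enough to prove
\begin{equation}
\label{1d}
\alpha^2\int_\R g^2\,dx\le\int_\R|g'|^2\,dx+\frac{60}{\eta^2}\int_ID^2\,dx.
\end{equation}
The number $D(x)$ is the distance in $\ell^2(\Z)$ from $(g(x+k))_k$ to the union of the coordinate axes. Hence $g\mapsto D$ is continuous from $L^2(\R)$ to $L^2(I)$, and we may assume that $g\in C^\infty_0(\R)$.

The functions $M$ and $D$ are then Lipschitz. On the set where the maximum is attained at the index $k$, they coincide with $|g(\cdot+k)|$ and $(\sum_{j\ne k}g(\cdot+j)^2)^{1/2}$, respectively. Therefore
\begin{equation}
\label{split}
|M'|^2+|D'|^2\le\sum_{k\in\Z}|g'(\cdot+k)|^2\qquad\mbox{ almost everywhere}.
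\end{equation}
Suppose that the maximum were attained at a unique index $k(x)$ for every $x\in\R$. Then $k(x)$ would be locally constant, in contradiction with $k(x+1)=k(x)-1$. So at some point it is attained at least twice, and there $M\le D$. After a translation, we have $M(1/2)\le D(1/2)$.

For $h\in C^1(\overline I)$ and $F$ Lipschitz, expanding $\int_I(F'-h\,F)^2\,dx\ge0$ gives
\[
\int_I\Big(|F'|^2+(h'+h^2)\,F^2\Big)\,dx\ge\Big[h\,F^2\Big]_{-1/2}^{1/2}.
\]
We use this with $F=M$ and $h=-\alpha\tan(\alpha x)$, and then with $F=D$ and $h=\mu\tanh(\mu x)$, where $\mu=7/\eta$. By periodicity,
\[
\int_I\big(|M'|^2-\alpha^2M^2\big)\,dx\ge-2\alpha\tan\frac\alpha2\;M\big(\tfrac12\big)^2,\qquad
\int_I\big(|D'|^2+\mu^2D^2\big)\,dx\ge2\mu\tanh\frac\mu2\;D\big(\tfrac12\big)^2.
\]
The sum of the right-hand sides is non-negative, because
\[
\alpha\tan\frac\alpha2\le\pi\cot\frac\eta2\le\frac{2\pi}{\eta}\le\frac7\eta\tanh\frac72\le\mu\tanh\frac\mu2.
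\]
We add the two inequalities and use \eqref{split}, together with $M^2+D^2=S$. This gives
\[
\alpha^2\int_\R g^2\,dx\le\int_\R|g'|^2\,dx+(\alpha^2+\mu^2)\int_ID^2\,dx.
\]
Since $\alpha^2+\mu^2\le60/\eta^2$, we have proved \eqref{1d}.
\end{proof}

\end{document}
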